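\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

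\title[Hydrodynamic Limit Beyond Shocks]{Quantum Relative Entropy and the Hydrodynamic Limit Beyond Shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Euler-scale hydrodynamics of driven spin-$\frac12$ chains for all times, including after shocks have formed. The dynamics is any translation-invariant, finite-range Lindblad evolution that conserves the magnetization, preserves the product Gibbs states, contains incoherent hopping, and has a nonzero convex or concave flux. We prove that the density converges to the entropy solution of the corresponding conservation law. At every positive time, the state also approaches the tensorized solution in relative entropy per site. The result requires neither attractiveness nor artificial viscosity, and it includes non-attractive classical exclusion processes as a special case. The proof follows the evolution of a quantum relative entropy in which each site is weighted by a function of the charge to its left. A cancellation in product states turns this evolution into a linear inequality for the joint law of height and density, and this inequality determines the limit.
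\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Driven Spin Chains and the Euler Scaling}

Place a spin $\frac12$ at each of the sites $1,\dots,N$, and regard an up spin as a particle. Let $a_x^*$ be the raising operator at $x$, and put $n_x=a_x^*a_x$. A basic model of driven quantum transport is the Lindblad equation
\begin{equation}\label{eq:example}
\partial_s\Gamma=-\ii[H_N,\Gamma]+\sum_{x=1}^{N-1}\Big(p_+\,\mathsf{D}[a_{x+1}^*a_x]+p_-\,\mathsf{D}[a_x^*a_{x+1}]\Big)\Gamma ,\qquad p_+\ne p_-,
\end{equation}
where $\mathsf{D}[L]\Gamma=L\Gamma L^*-\frac12(L^*L\Gamma+\Gamma L^*L)$ and
\[
H_N=\sum_{x=1}^{N-1}\big(a_x^*a_{x+1}+a_{x+1}^*a_x+\Delta\, n_xn_{x+1}\big)
\]
is the XXZ Hamiltonian. Without $H_N$, the diagonal of $\Gamma$ evolves as the asymmetric simple exclusion process. With $H_N$, the diagonal is coupled to the coherences and no longer obeys a closed equation.

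In the \textit{Euler scaling} one sets $\xi=x/N$ and $t=s/N$, and keeps all couplings fixed as $N\to\infty$. The density $u(t,\xi)$ is expected to solve
\begin{equation}\label{eq:claw}
\partial_tu+\partial_\xi J(u)=0,
\end{equation}
where $J(m)$ is the current in the product state of density $m$. For \eqref{eq:example} it is $J(m)=(p_+-p_-)m(1-m)$. Smooth solutions of \eqref{eq:claw} generally break down in finite time, and weak solutions are not unique. The problem is to show that the microscopic dynamics follows the \textit{entropy solution} for all times.

\subsubsection{Before shocks: the relative entropy method.}

For classical systems, Yau's method \cite{Yau,OVY} compares the law of the system with a local equilibrium built from a smooth solution. Nachtergaele and Yau \cite{NY} used it to derive smooth solutions of the Euler equations from fermionic dynamics, under ergodicity and cutoff hypotheses. Linearized Euler equations for isolated spin chains were obtained by Doyon \cite{Doyon}.

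Ampelogiannis and Doyon \cite{AD} introduced a family of nearest-neighbor open chains that contains \eqref{eq:example}. They computed the flux and bounded the linear-response diffusion strength from below. The hydrodynamic reading of their bound assumes that the current overlaps with no conserved quantity other than the magnetization. Fluctuations in models of the form \eqref{eq:example} are studied in the physics literature in \cite{Liu}.

One motivation is the work of Guo, Liang and Wang \cite{GLW}; see also \cite{AC}, and \cite{JW} for the classical method. They treat mean-field systems through the quantum relative entropy
\[
S(\Gamma,\Gamma')=\tr\Gamma(\log\Gamma-\log\Gamma')
\]
with a tensorized reference state. For Lindblad dynamics, they first use the monotonicity of $S$ to discard the part of the generator that drives both arguments. They then control the remaining defect through cancellations in the product state, and conclude by Gronwall's lemma. In a hydrodynamic problem, the constant in such a Gronwall argument involves $\norm{\partial_\xi u}_\infty$, so the argument ends at the first shock.

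\subsubsection{Beyond shocks.}

In the classical theory there are two general ways to pass through shocks. The first requires an \textit{attractive} process, that is, one whose copies can be coupled so as to preserve the order of configurations. The coupling gives a microscopic form of Kruzhkov's inequalities; see Rezakhanlou \cite{Rez} and Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS}. The second, developed by Fritz \cite{Fritz}, Fritz and T\'oth \cite{FT}, and Fritz and Nagy \cite{FN}, uses compensated compactness. It does not need attractiveness, but it changes the model by adding a symmetric stirring whose rate diverges with $N$.

To our knowledge, the limit beyond shocks has remained open for general non-attractive systems with fixed rates, even with a single conservation law and a convex flux. The difficulty is that the entropy bound controls the density on mesoscopic blocks only, and does not obviously exclude oscillations on longer scales. For a chain such as \eqref{eq:example}, no order-preserving coupling is available.

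\subsection{The Height-Weighted Entropy.}

Like \cite{GLW}, we use monotonicity and a cancellation in product states, but we avoid the Gronwall argument. By the chain rule, $\tr\Gamma\log\Gamma$ is a sum over sites $x$ of relative entropies, which measure the information added by site $x+1$ to the sites $1,\dots,x$. We multiply the $x$-th term by
\[
\varphi(t,x/N,Q_x/N)\ge 0,\qquad Q_x=n_1+\dots+n_x .
\]
The operator $Q_x$ is the \textit{height}. Because charge is conserved, $Q_x$ commutes with the marginal on $1,\dots,x$, so the weight is compatible with the noncommutative entropy. Each local term of the generator decreases all the relative entropies to its right and leaves those to its left unchanged. Only a bounded number of terms remain, and they can be evaluated in a locally tensorized state.

The outcome is an entropy inequality whose test function depends on the height at the microscopic scale. Such test functions are the ones used by De Lellis, Otto and Westdickenberg \cite{DOW} to prove that a single convex entropy selects the solution of \eqref{eq:claw}, a fact due to Panov \cite{Panov}. We apply their argument to the upper and lower envelopes of the support of the limiting law, in the spirit of Barles and Perthame \cite{BP}. This excludes oscillations, randomness and non-entropic shocks at the same time.

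Three further ideas have classical origins. Local balances of microscopic entropy go back to Holley \cite{Holley}, and appear in the large deviation theory of Jensen and Varadhan for the totally asymmetric exclusion process \cite{Var}. Our local tensorization is a one-block estimate \cite{GPV} with quantum side information. The convergence of the entropy per site at positive times was studied for classical models by Kosygina \cite{Kos}.

\medskip

The paper makes three contributions. It proves the Euler limit for all times for a general class of interacting open quantum chains. It obtains the same limit for non-attractive classical exclusion processes with fixed rates. It also shows that every initial state with a density profile, pure or mixed, is in local equilibrium in the sense of relative entropy at every positive time.

\subsection{Organization of the Paper.}

Section~\ref{sec:main} states the results. Section~\ref{sec:method} reduces Theorem~\ref{thm:main} to four propositions, and Section~\ref{sec:prelim} collects the entropy inequalities that they use. The propositions are proved in Sections~\ref{sec:tensor}--\ref{sec:selection}. Theorems~\ref{thm:entropy} and~\ref{thm:line} are proved in Sections~\ref{sec:entropy} and~\ref{sec:line}.

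\section{Main Results}\label{sec:main}

We write $Z_x=2n_x-\one$, $Q_0=0$, and $\tau_y$ for the translation by $y$ sites to the right. Operators are extended by the identity to the sites on which they do not act. For $m\in[0,1]$, let
\[
\gamma_m=m\,n+(1-m)(\one-n)
\]
be the diagonal one-site state of density $m$, and let $\av{\cdot}_m$ be the expectation in the product of these states. The operator, trace and Hilbert--Schmidt norms are $\norm{\cdot}$, $\norm{\cdot}_1$ and $\norm{\cdot}_2$.

Fix $r\ge2$, a self-adjoint operator $H$, and finitely many jump operators $L_i$, all acting on the sites $1,\dots,r$. Put $L_{i,y}=\tau_yL_i$ and
\[
\cL_y(\Gamma)=-\ii[\tau_yH,\Gamma]+\sum_i\mathsf{D}[L_{i,y}]\Gamma .
\]
Thus $\cL_y$ acts on the window $y+1,\dots,y+r$. In macroscopic time, the density operator of the chain solves
\begin{equation}\label{eq:lindblad}
\partial_t\Gamma^N_t=N\sum_{y=0}^{N-r}\cL_y(\Gamma^N_t).
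\end{equation}

\begin{assumption}\label{ass}
The generator has the following properties.
\begin{enumerate}
\item The operators $H$ and $L_i$ commute with $Q_r$.
\item There is a self-adjoint $w$ on the sites $1,\dots,r-1$, commuting with $Q_{r-1}$, such that
\[
\Omega:=\sum_i[L_i,L_i^*]=\tau_1w-w .
\]
\item The unital $*$-algebra generated by the translates of the $L_i$ contains $a_2^*a_1$.
\item The flux $J(m):=\sum_{k=1}^rk\av{\Omega n_k}_m$ is convex or concave on $[0,1]$, and is not identically zero.
\end{enumerate}
\end{assumption}

Condition (2) is called local detailed balance in \cite{AD}. Expanding $\Omega$ in Pauli strings shows that it holds exactly when the maximally mixed state is stationary on all large rings. By (1), every $\gamma_m^{\otimes N}$ is then stationary there. The function $J$ is the mean displacement of charge per site and unit time in these states. With $W(m)=\av{w}_m$, condition (2) gives
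\begin{equation}\label{eq:JW}
J(m)=\sum_k\big(\av{wn_k}_m-mW(m)\big)=m(1-m)W'(m).
\end{equation}
Hence $J$ is a polynomial vanishing at $0$ and $1$, and in (4) it is strictly convex or strictly concave. Apart from (1), nothing is required of $H$.

\begin{remark}[Quantum examples]
Every chain in the family of \cite{AD} with nonzero current satisfies Assumption~\ref{ass}. In that family $r=2$ and $\Omega=\beta(n_2-n_1)$, so $J(m)=\beta m(1-m)$. If $\beta\neq0$, the algebra in (3) contains the spectral projections $n_1(\one-n_2)$ and $n_2(\one-n_1)$ of $\Omega$. Compressing a suitable $L_i$ or $L_i^*$ between them gives a nonzero multiple of $a_2^*a_1$. The model \eqref{eq:example} has $\beta=p_+-p_-$, and its Hamiltonian may be replaced by any finite-range, charge-conserving one.
\end{remark}

\begin{remark}[Classical examples]\label{rmk:classical}
Take $H=0$ and jump operators of the form $\sqrt{c}\,a_y^*a_x$, where $c\ge0$ is a function of finitely many other occupation numbers. On diagonal states, \eqref{eq:lindblad} is then the forward equation of an exclusion process with speed change. Conditions (1)--(3) hold whenever the Bernoulli measures are invariant and the rate of the jump $x\to x+1$ is strictly positive.

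For instance, add to the asymmetric simple exclusion process an exchange across $(x,x+1)$ at rate $\alpha n_{x+3}$, with $\alpha>0$. This does not change $J$. The process is not attractive, since adding a particle at $x+3$ raises the rate at which $x$ is vacated.
\end{remark}

\subsection{The Hydrodynamic Limit Beyond Shocks.}

A sequence of states $\Gamma^N$ \textit{has profile} $u:[0,1]\to[0,1]$ if
\begin{equation}\label{eq:profile}
\tr\Gamma^N\Big(\frac1N\sum_{x}f(x/N)\,n_x-\int fu\Big)^2\longrightarrow0\qquad\text{for all } f\in C([0,1]).
\end{equation}
Since $0\le n_x\le\one$, this is equivalent to $Q_{\lfloor N\xi\rfloor}/N\to\int_0^\xi u$ in mean square for every $\xi\in[0,1]$.

The ends of the chain are closed, and this is most easily expressed through the height. Extend $J$ to a $C^1$ function on $\R$ that is affine outside $[0,1]$. Given $u_0$, put $\sh_0(\xi)=\int_0^\xi u_0$ and consider
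\begin{equation}\label{eq:HJ}
\begin{gathered}
\partial_t\sh+J(\partial_\xi\sh)=0\quad\text{in }(0,\infty)\times(0,1),\\
\sh(0,\cdot)=\sh_0,\qquad \sh(t,0)=0,\qquad \sh(t,1)=\sh_0(1).
\end{gathered}
\end{equation}
We use three standard facts about this equation.
\begin{itemize}
\item[(P1)] Suppose that a bounded upper semicontinuous viscosity subsolution lies below a bounded lower semicontinuous supersolution on the parabolic boundary of $[0,T)\times[0,1]$. Then it does so everywhere \cite[Theorem 8.2]{CIL}.
\item[(P2)] Lipschitz viscosity solutions satisfy the equation almost everywhere. Two of them that agree on $[a,b]$ at time $t_0$ agree on $[a+v\theta,b-v\theta]$ at time $t_0+\theta$, where $v=\max|J'|$ \cite{CL}.
\item[(P3)] On $\R$, the derivative of the viscosity solution with Lipschitz data is the Kruzhkov entropy solution of \eqref{eq:claw}, which belongs to $C([0,\infty);L^1_{\rm loc})$ \cite{KR,Kru}.
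\end{itemize}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, and let $u_0:[0,1]\to[0,1]$ be measurable. Problem \eqref{eq:HJ} has a unique continuous viscosity solution $\sh$. It is Lipschitz, and $u=\partial_\xi\sh$ takes values in $[0,1]$. If $\Gamma_0^N$ has profile $u_0$, then the solution $\Gamma^N_t$ of \eqref{eq:lindblad} has profile $u(t,\cdot)$ for every $t\ge0$.
\end{theorem}

By (P2) and (P3), $u$ is an entropy solution of \eqref{eq:claw} in $(0,\infty)\times(0,1)$, and $u\in C([0,\infty);L^1(0,1))$. The boundary conditions in \eqref{eq:HJ} say that no mass crosses the ends.

\begin{remark}
In contrast with the relative entropy results quoted above, Theorem~\ref{thm:main} assumes no regularity of $u$ and no smallness of the initial relative entropy. On the other hand, it gives no rate of convergence. The proof needs one space dimension, where a height exists. It also needs condition (4), without which a single entropy does not select a unique solution.
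\end{remark}

\subsection{Relative Entropy and Local Equilibrium.}

Let $u_x(t)$ be the average of $u(t,\cdot)$ over $[(x-1)/N,x/N]$. Since $u$ may take the values $0$ and $1$, we regularize the tensorized solution. For $0<\kappa<\frac12$, set
\[
\gamma_t^{N,\kappa}=\bigotimes_{x=1}^N\gamma_{\kappa+(1-2\kappa)u_x(t)} .
\]

\begin{theorem}\label{thm:entropy}
Under the hypotheses of Theorem~\ref{thm:main}, for every $t>0$ and $0<\kappa<\frac12$,
\[
\limsup_{N\to\infty}\frac1N\,S\big(\Gamma_t^N,\gamma_t^{N,\kappa}\big)\le\log\frac1{1-2\kappa}.
\]
\end{theorem}

Let $\Gamma_{t,x}^{N:k}$ be the marginal on the sites $x+1,\dots,x+k$. Relative entropy with respect to a product state is superadditive over disjoint blocks. The relative entropies of these marginals therefore sum to at most $kS(\Gamma_t^N,\gamma_t^{N,\kappa})$. Applying Pinsker's inequality and letting $\kappa\to0$ gives the following consequence.

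\begin{corollary}
Under the same hypotheses, for every $t>0$ and $k\ge1$,
\[
\lim_{N\to\infty}\frac1N\sum_{x=0}^{N-k}\norm{\Gamma_{t,x}^{N:k}-\gamma_{u_{x+1}(t)}\otimes\dots\otimes\gamma_{u_{x+k}(t)}}_1=0 .
\]
\end{corollary}

\subsection{The Infinite Chain.}

The generator $\sum_{y\in\Z}\cL_y$ defines a dynamics on the states of the infinite chain \cite{NVZ}. Profiles on $\R$ are defined as in \eqref{eq:profile}, with $f\in C_c(\R)$.

\begin{theorem}\label{thm:line}
Let Assumption~\ref{ass} hold, and let $\omega^N$ be states of the infinite chain with profile $u_0:\R\to[0,1]$. For every $t\ge0$, the states evolved for time $Nt$ have profile $u(t,\cdot)$, where $u$ is the Kruzhkov entropy solution of \eqref{eq:claw} with initial datum $u_0$.
\end{theorem}

\section{Weighted Relative Entropy Method: Proof of Theorem \ref{thm:main}.}\label{sec:method}

This section states four propositions and deduces Theorem~\ref{thm:main} from them. We begin with two reductions.

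Reflecting the chain preserves Assumption~\ref{ass} and replaces $J$ by $-J$. The map $\sh\mapsto\sh_0(1)-\sh(t,1-\xi)$ sends viscosity solutions of one problem to those of the other. We may therefore assume that $J$ is strictly convex.

Next, let $\mathcal P$ be the pinching by the spectral projections of $Q_N$, which commutes with the evolution. We replace $\Gamma_0^N$ by
\begin{equation}\label{eq:reduction}
(1-N^{-1})\,\mathcal P\Gamma_0^N+N^{-1}2^{-N}\one .
\end{equation}
At any time, this changes the expectation of a diagonal observable $A$ by at most $2\norm{A}/N$. It changes $\tr\Gamma_t^N\log\Gamma_t^N$ by $O(\log N)$, because $\mathcal P$ involves $N+1$ projections. Neither change affects Theorems~\ref{thm:main} and~\ref{thm:entropy}. From now on $\Gamma=\Gamma^N_t$ commutes with $Q_N$. It is also faithful, because a Lindblad evolution dominates its no-jump part, which is a conjugation by an invertible operator.

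We fix $T>0$, take $N$ large, and write $\av{A}=\tr\Gamma A$. Constants may depend on the generator, on $T$ and on the test function, but not on $N$, $t$ or the site.

\subsection{Local Tensorization.}

Let $\Gamma^x$ be the marginal on $1,\dots,x$, with $\Gamma^0=1$. Let
\[
\Gamma^{x+}=\tfrac12\big(\Gamma^{x+1}+Z_{x+1}\Gamma^{x+1}Z_{x+1}\big)
\]
be the next marginal with its last site dephased. For $0\le x<N$, define
\[
X_x=\log\Gamma^{x+}-\log\Gamma^x,\qquad Y_x=\log\Gamma^{x+1}-\log\Gamma^{x+}.
\]
These operators sum to $\log\Gamma$. Since $\Gamma^{x+}\le\Gamma^x\otimes\one$ and $\Gamma^{x+1}\le2\Gamma^{x+}$, operator monotonicity of the logarithm and positivity of relative entropy give
\begin{equation}\label{eq:XYbounds}
X_x\le0,\qquad Y_x\le\log2,\qquad \av{X_x}\ge-\log2,\qquad \av{Y_x}\ge0 .
\end{equation}
The marginal $\Gamma^x$ commutes with $Q_x$, and $\Gamma^{x+}$ commutes with both $Q_x$ and $Q_{x+1}$. Consequently
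\begin{equation}\label{eq:commute}
[X_x,Q_{x'}]=0\ \text{ for }x'\ge x,\qquad [Y_x,Q_{x'}]=0\ \text{ for }x'\ge x+1 .
\end{equation}
The intermediate state $\Gamma^{x+}$ is inserted in order to obtain \eqref{eq:commute}.

Put $\ell=\lfloor N^{1/6}\rfloor$, and call $B_N=\{y:2\ell\le y\le N-2\ell\}$ the bulk. For $y\in B_N$, define the local density
\[
\sm_y=\frac{Q_y-Q_{y-\ell}+1}{\ell+2},
\]
with spectral projections $P_m$. The locally tensorized state on the sites $1,\dots,y+r$ is
\[
\widehat\Gamma=\sum_mP_m\Gamma^yP_m\otimes\gamma_m^{\otimes r}.
\]
It depends on $y$ and $t$. For $y\le x<y+r$, the analogue of $Y_x$ for $\widehat\Gamma$ is zero. The analogue of $X_x$ is
\begin{equation}\label{eq:Xhat}
\widehat X_x=\lambda(\sm_y)\,n_{x+1}+\log(1-\sm_y),\qquad\lambda(m):=\log\frac m{1-m},
\end{equation}
and $\|\widehat X_x\|\le\log(\ell+2)$. We measure the error by
\[
\eps_y=\big\|\Gamma^{y+r}-\widehat\Gamma\big\|_1+\ell^{-1},\qquad\delta_y=\sqrt{\eps_y}\,\log\ell .
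\]
Note that $\eps_y\log\ell$ and $N^{-1}\log\ell$ are both $O(\delta_y)$.

\begin{proposition}[Local tensorization]\label{prop:tensor}
We have
\begin{equation}\label{eq:deltasmall}
\lim_{N\to\infty}\frac1N\sum_{y\in B_N}\int_0^T\delta_y\dd t=0 .
\end{equation}
Moreover, if $y\in B_N$, $y\le x<y+r$, and $D$ is either $X_x-\widehat X_x$ or $Y_x$, then
\begin{equation}\label{eq:Dbounds}
D\le\log(\ell+2),\qquad\av{D^2}^{1/2}\le C\delta_y .
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec:tensor}.

\subsection{Evolution of the Weighted Entropy.}

A \textit{test function} is a $C^2$ function $\varphi(t,\xi,z)$ on $[0,T]\times[0,1]^2$ that vanishes near $t\in\{0,T\}$ and near $\xi\in\{0,1\}$. Fix a test function $\varphi\ge0$ and put $\Phi_x=\varphi(t,x/N,Q_x/N)$. Choose $c$ such that $\norm{\Phi_x-\Phi_{x'}}\le c/N$ whenever $|x-x'|\le r$. The weighted entropy is
\[
\cS(t)=\av{\Xi},\qquad\Xi=\sum_{x=0}^{N-1}\big(\Theta_xX_x+\Theta_{x+1}Y_x\big),\qquad\Theta_x=\Phi_x+\frac cN .
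\]
The shift $c/N$ ensures that, for a given $y$, the operators
\begin{equation}\label{eq:psi}
\psi_x=N(\Theta_x-\Phi_{y+r}),\qquad y\le x\le y+r,
\end{equation}
satisfy $0\le\psi_x\le2c$. We write $\Omega_y=\tau_y\Omega$.

\begin{proposition}[Entropy production]\label{prop:evolution}
For every $t\in[0,T]$,
\begin{equation}\label{eq:evolution}
\begin{split}
\frac1N\frac{\dd\cS}{\dd t}\le{}&\frac1N\sum_{x=0}^{N-1}\av{(\partial_t\Phi_x)X_x+(\partial_t\Phi_{x+1})Y_x}+\sum_{y\in B_N}\av{\Phi_{y+r}\Omega_y}\\
&+\frac1N\sum_{y\in B_N}\tr\Big(\widehat\Gamma\,\Omega_y\sum_{x=y}^{y+r-1}\psi_x\widehat X_x\Big)+\frac CN\sum_{y\in B_N}\delta_y+\frac{C\ell}N .
\end{split}
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec:evolution}.

\subsection{Cancellation Rule and the Limiting Inequality.}

The operators $Q_y$ and $\sm_y$ commute. Hence
\[
\int g\dd\mu_N=\frac1N\sum_{y\in B_N}\int_0^T\av{g(t,y/N,Q_y/N,\sm_y)}\dd t
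\]
defines a measure $\mu_N$ on $[0,T]\times[0,1]^3$, whose coordinates we denote by $(t,\xi,z,m)$. Introduce
\[
\eta(m)=m\log m+(1-m)\log(1-m),\qquad q(m)=\lambda(m)J(m)-W(m).
\]
Both functions are continuous on $[0,1]$. By \eqref{eq:JW}, $q'=\eta'J'$ on $(0,1)$, so $(\eta,q)$ is an entropy pair for \eqref{eq:claw}.

\begin{proposition}[Limiting inequality]\label{prop:cancel}
Let $\mu$ be a weak limit point of $\mu_N$. Its $(t,\xi)$-marginal is Lebesgue measure, and on its support
\begin{equation}\label{eq:support}
0\le z\le\xi,\qquad0\le\sh_0(1)-z\le1-\xi .
\end{equation}
For every $C^2$ function $\varphi(t,\xi,z)$ that vanishes at $t=T$,
\begin{equation}\label{eq:A}
\int\big(\partial_t\varphi-J(m)\,\partial_z\varphi\big)\dd\mu=-\int_0^1\varphi(0,\xi,\sh_0(\xi))\dd\xi .
\end{equation}
For every test function $\varphi$,
\begin{equation}\label{eq:B}
\int\big(\partial_\xi\varphi+m\,\partial_z\varphi\big)\dd\mu=0 .
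\end{equation}
For every test function $\varphi\ge0$,
\begin{equation}\label{eq:C}
\int\Big(\eta(m)\,\partial_t\varphi+q(m)\,\partial_\xi\varphi+\big(mq(m)-\eta(m)J(m)\big)\partial_z\varphi\Big)\dd\mu\ge0 .
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec:cancel}. The coefficient of $\partial_z\varphi$ in \eqref{eq:C} is a product of functions of the same microscopic density $m$. This is what rules out oscillations at intermediate scales.

\subsection{Selection of the Entropy Solution.}

The next statement makes no reference to the chain.

\begin{proposition}[Selection]\label{prop:selection}
Let $\mu$ be any measure with the properties listed in Proposition~\ref{prop:cancel}. Then \eqref{eq:HJ} has a continuous viscosity solution $\sh$ on $[0,T)\times[0,1]$, and $z=\sh(t,\xi)$ holds $\mu$-almost everywhere.
\end{proposition}

The proof is in Section~\ref{sec:selection}.

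\subsection{Proof of Theorem \ref{thm:main}.}

\begin{proof}
Every $u_0$ is the profile of some sequence of product states, and the measures $\mu_N$ are bounded on a compact space. Propositions~\ref{prop:cancel} and~\ref{prop:selection} therefore produce a solution $\sh$ on $[0,T)\times[0,1]$. It is unique by (P1). As $T$ is arbitrary, it is defined for all times.

Now let $\Gamma^N_0$ be any sequence with profile $u_0$, and set
\[
g_N(t,\xi)=\av{\big(Q_{\lfloor N\xi\rfloor}/N-\sh(t,\xi)\big)^2}.
\]
Every limit point of $\mu_N$ is carried by the graph of $\sh$, so $\int_0^T\int_0^1g_N\to0$.

At most $r-1$ of the generators $\cL_y$ act nontrivially on a function of $Q_x$. For these $y$, the operator $Q_y$ commutes with $\tau_yH$ and the $L_{i,y}$, and $\norm{Q_x-Q_y}\le r$. It follows that
\[
\Big|\frac{\dd}{\dd t}\av{(Q_x/N)^k}\Big|\le C\qquad(k=1,2).
\]
Also $0\le Q_{x+1}-Q_x\le\one$. Thus the $g_N$ are equicontinuous up to an error $O(1/N)$, and $g_N\to0$ pointwise.

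In particular, $\sh(t,\xi)=\lim_N\av{Q_{\lfloor N\xi\rfloor}}/N$. This shows that $\sh$ is Lipschitz with $0\le\partial_\xi\sh\le1$, and that $\Gamma_t^N$ has profile $\partial_\xi\sh(t,\cdot)$.
\end{proof}

\section{Quantum Relative Entropy Preliminaries.}\label{sec:prelim}

We use the following standard facts; see \cite{Wat}. For positive operators, $\tr A(\log A-\log B)$ does not increase when the same quantum channel is applied to $A$ and $B$. If $P_1,\dots,P_k$ are orthogonal projections that sum to $\one$, then $A\le k\sum_jP_jAP_j$ for every $A\ge0$. A bipartite state satisfies $\rho_{12}\le d_2\,\rho_1\otimes\one$, where $d_2$ is the dimension of the second factor. Finally, any two states satisfy
\begin{equation}\label{eq:PS}
\norm{\sqrt\rho-\sqrt\sigma}_2^2\le\norm{\rho-\sigma}_1\le2\norm{\sqrt\rho-\sqrt\sigma}_2 .
\end{equation}

\begin{lemma}[Dissipation]\label{lem:diss}
Let $x\ge y+r$, and let $\rho$ be a faithful state on $1,\dots,x$ that commutes with $Q_x$. If $\theta\ge0$ is a function of $Q_x$, then
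\[
\tr\big(\cL_y(\rho)\,\theta\log\rho\big)\le\tr(\rho\,\theta\,\Omega_y)-\sum_i\big\|\theta^{1/2}[L_{i,y},\sqrt\rho\,]\big\|_2^2 .
\]
\end{lemma}

\begin{proof}
The Hamiltonian term vanishes, since $\rho$ commutes with $\theta\log\rho$. Choose a joint eigenbasis $(e_a)$ of $\rho$ and $Q_x$, in which $\rho$ and $\theta$ have eigenvalues $p_a$ and $\theta_a$. A jump operator $L$ contributes
\[
\sum_{a,b}\theta_a\,|\langle e_b,Le_a\rangle|^2\,p_a\log\frac{p_b}{p_a},
\]
because $\langle e_b,Le_a\rangle\ne0$ forces $\theta_a=\theta_b$. The inequality $\log s\le2(\sqrt s-1)$ gives
\[
p_a\log\frac{p_b}{p_a}\le p_b-p_a-(\sqrt{p_a}-\sqrt{p_b})^2 .
\]
Summing over $a$, $b$ and $L$ proves the claim.
\end{proof}

The next lemma compares logarithms with a constant that does not depend on the dimension. Its proof uses the probability distribution of Nussbaum and Szko{\l}a \cite{NS}.

\begin{lemma}[Comparison of logarithms]\label{lem:log}
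Let $\rho$ and $\sigma$ be faithful states with $\rho\le K\sigma$. For every $M\ge e^2$,
\[
\tr\rho\,(\log\rho-\log\sigma)^2\le4(\log M)^2\Big(\norm{\rho-\sigma}_1+\frac KM\Big).
\]
\end{lemma}

\begin{proof}
Let $(p_a,e_a)$ and $(s_b,f_b)$ be the eigenpairs of $\rho$ and $\sigma$. Give the pair $(a,b)$ probability $p_a|\langle e_a,f_b\rangle|^2$, and put $R=p_a/s_b$. The left side of the claim equals $\E(\log R)^2$. Moreover,
\[
\E R=\tr\rho^2\sigma^{-1}\le K,\qquad\E(1-R^{-1/2})^2=\norm{\sqrt\rho-\sqrt\sigma}_2^2 .
\]
By \eqref{eq:PS}, it suffices to check that
\[
(\log R)^2\le4(\log M)^2\big((1-R^{-1/2})^2+R/M\big).
\]
For $R\le1$, use $|\log R|\le2(R^{-1/2}-1)$. For $1<R\le M$, the ratio $\log R/(1-R^{-1/2})$ is increasing and is at most $2\log M$ at $R=M$. For $R\ge M$, the ratio $(\log R)^2/R$ is decreasing.
\end{proof}

\section{Local Tensorization: Proof of Proposition \ref{prop:tensor}.}\label{sec:tensor}

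The total entropy production is bounded. We show that this makes a typical block nearly diagonal and nearly exchangeable, jointly with everything to its left.

\begin{proof}
\noindent\textbf{Step 1.}
Put $\cD_y=\sum_i\|[L_{i,y},\sqrt\Gamma]\|_2^2$. We apply Lemma~\ref{lem:diss} with $x=N$ and $\theta=\one$. Since $\sum_y\Omega_y$ telescopes,
\begin{equation}\label{eq:global}
\frac{\dd}{\dd t}\,\frac1N\tr\Gamma\log\Gamma\le2\norm w-\sum_y\cD_y .
\end{equation}
As $-N\log2\le\tr\Gamma\log\Gamma\le0$, we obtain
\begin{equation}\label{eq:Dirichlet}
\int_0^T\sum_y\cD_y\dd t\le\log2+2T\norm w .
\end{equation}

\medskip\noindent\textbf{Step 2.}
Both $Z_1Z_2$ and the swap of sites $1$ and $2$ are polynomials in $a_2^*a_1$ and its adjoint. By Assumption~\ref{ass}(3), they are polynomials in finitely many translates of the $L_i$ and $L_i^*$. Note that $\|[L^*,\sqrt\Gamma]\|_2=\|[L,\sqrt\Gamma]\|_2$. The Leibniz rule and \eqref{eq:PS} thus give
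\begin{equation}\label{eq:invariance}
\norm{U\Gamma U^*-\Gamma}_1\le CE_y,\qquad E_y:=\Big(\sum_{|x-y|\le2\ell}\cD_x\Big)^{1/2},
\end{equation}
whenever $y\in B_N$ and $U$ is $Z_xZ_{x+1}$ or the swap of $x$ and $x+1$, with $|x-y|\le\ell$.

Let $I=\{y-\ell+1,\dots,y+\ell\}$. Consider the unitaries
\[
U_\pi\prod_{x\in A}(Z_xZ_{y+\ell+1}),\qquad A\subset I,
\]
where $U_\pi$ permutes the sites of $I$. Each is a product of at most $C\ell^2$ of the unitaries in \eqref{eq:invariance}. Average $\Gamma$ over conjugation by all of them, and take the marginal on $1,\dots,y+\ell$. The resulting state $G$ satisfies
\begin{equation}\label{eq:G}
\big\|\Gamma^{y+\ell}-G\big\|_1\le C\ell^2E_y .
\end{equation}
Site $y+\ell+1$ has been traced out, so $G$ is obtained from $\Gamma^{y+\ell}$ by dephasing every site of $I$ and then symmetrizing. Therefore
\[
G=\sum_{k=0}^{2\ell}\sigma_k\otimes\mathsf U_k,\qquad\sigma_k\ge0,\qquad\sum_k\tr\sigma_k=1 .
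\]
Here $\sigma_k$ acts on $1,\dots,y-\ell$, and $\mathsf U_k$ is the uniform distribution on the configurations of $k$ particles in $I$.

\medskip\noindent\textbf{Step 3.}
Let $\mathcal R$ be the channel $\rho\mapsto\sum_mP_m\rho P_m\otimes\gamma_m^{\otimes r}$, so that $\widehat\Gamma=\mathcal R\Gamma^y$.

Under $\mathsf U_k$, the number $k'$ of particles in the left half of $I$ has mean $k/2$ and variance at most $\ell/4$. Given the configuration of the left half, the sites $y+1,\dots,y+r$ are a sample without replacement from $\ell$ sites that contain $k-k'$ particles. Their law differs in trace norm from $\gamma_m^{\otimes r}$, with $m=(k'+1)/(\ell+2)$, by at most $C(1+|k-2k'|)/\ell$. Averaging over $k'$ and $k$ gives
\[
\norm{G^{y+r}-\mathcal RG^y}_1\le C\ell^{-1/2}.
\]
Channels contract the trace norm, so \eqref{eq:G} yields $\eps_y\le C\ell^{-1/2}+C\ell^2E_y$. By the Cauchy--Schwarz inequality and \eqref{eq:Dirichlet},
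\[
\frac1N\sum_{y\in B_N}\int_0^T\eps_y\dd t\le C\ell^{-1/2}+C\ell^{5/2}N^{-1/2}\le CN^{-1/12}.
\]
A second application of Cauchy--Schwarz proves \eqref{eq:deltasmall}.

\medskip\noindent\textbf{Step 4.}
The first bound in \eqref{eq:Dbounds} follows from \eqref{eq:XYbounds} and \eqref{eq:Xhat}. For the second, note that $\sm_y$ has $\ell+1$ eigenvalues, and that $\gamma_m\ge(\ell+2)^{-1}$ for each of them. Hence
\[
\Gamma^{y+r}\le2^r\,\Gamma^y\otimes\one\le2^r(\ell+1)\sum_mP_m\Gamma^yP_m\otimes\one\le K\widehat\Gamma,\qquad K=2^r(\ell+2)^{r+1}.
\]
Partial traces and dephasing preserve this inequality and contract the trace distance.

Let $\rho$ be one of $\Gamma^x$, $\Gamma^{x+}$, $\Gamma^{x+1}$, and let $\widehat\rho$ be obtained from $\widehat\Gamma$ in the same way. Lemma~\ref{lem:log} with $M=K\ell$ gives
\[
\av{(\log\rho-\log\widehat\rho\,)^2}=\tr\rho\,(\log\rho-\log\widehat\rho\,)^2\le C\delta_y^2 .
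\]
For $\rho=\Gamma^{x+}$, the equality holds because both logarithms commute with $Z_{x+1}$. Each of $X_x-\widehat X_x$ and $Y_x$ is a difference of two operators of the form $\log\rho-\log\widehat\rho$. The triangle inequality for $D\mapsto\|D\sqrt\Gamma\|_2$ completes the proof.
\end{proof}

\section{Evolution of the Weighted Entropy: Proof of Proposition \ref{prop:evolution}.}\label{sec:evolution}

We treat each local generator $\cL_y$ separately. The terms of $\Xi$ outside its window are discarded exactly. Approximations are made only in terms that already carry a factor $1/N$.

\begin{proof}
\noindent\textbf{Step 1.}
Let $\rho_s$ be a differentiable family of faithful states, all commuting with a fixed self-adjoint operator $\theta$. On each eigenspace of $\theta$ we have $\tr\rho_s\,\partial_s\log\rho_s=\tr\partial_s\rho_s$. Therefore
\[
\tr(\rho_s\theta\,\partial_s\log\rho_s)=\tr(\theta\,\partial_s\rho_s).
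\]
Apply this to the two logarithms in $X_x$, with $\theta=\Theta_x$, and to the two logarithms in $Y_x$, with $\theta=\Theta_{x+1}$. In each case the two contributions are equal and cancel.

Thus, along any differentiable family of faithful states commuting with $Q_N$, and with the weights held fixed,
\begin{equation}\label{eq:variation}
\partial_s\av{\Theta_xX_x}=\tr\big((\partial_s\Gamma)\Theta_xX_x\big),\qquad
\partial_s\av{\Theta_{x+1}Y_x}=\tr\big((\partial_s\Gamma)\Theta_{x+1}Y_x\big).
\end{equation}
By \eqref{eq:lindblad}, $N^{-1}\dd\cS/\dd t$ equals the first sum in \eqref{eq:evolution} plus $\sum_y\tr(\cL_y(\Gamma)\Xi)$.

\medskip\noindent\textbf{Step 2.}
Fix $y$. For $x<y$, the $x$-th term of $\Xi$ acts on the sites $1,\dots,y$, so it contributes zero to $\tr(\cL_y(\Gamma)\Xi)$.

Let $x\ge y+r$, and let $\Pi_k$ be the spectral projections of $Q_x$. Then
\[
\av{\Theta_xX_x}=\sum_k\Big(\varphi\big(t,\tfrac xN,\tfrac kN\big)+\frac cN\Big)\,S\big(\Pi_k\Gamma^{x+},\,\Pi_k\Gamma^x\otimes\one\big).
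\]
The channel $e^{s\cL_y}$ commutes with multiplication by $\Pi_k$ and with all operations on the sites to the right of $x$. When $\Gamma$ is replaced by $e^{s\cL_y}\Gamma$, both arguments of each relative entropy evolve by this same channel. The coefficients are nonnegative, so the sum is nonincreasing in $s$. By \eqref{eq:variation},
\[
\tr\big(\cL_y(\Gamma)\Theta_xX_x\big)\le0 .
\]
The same argument applies to $\av{\Theta_{x+1}Y_x}$, with the spectral projections of $Q_{x+1}$ and the pair $(\Gamma^{x+1},\Gamma^{x+})$.

Only the terms with $y\le x<y+r$ remain. Using \eqref{eq:psi} and telescoping, we get
\begin{equation}\label{eq:local}
\begin{split}
\tr\big(\cL_y(\Gamma)\Xi\big)\le{}&\tr\big(\cL_y(\Gamma)\,\Phi_{y+r}(\log\Gamma^{y+r}-\log\Gamma^y)\big)\\
&+\frac1N\sum_{x=y}^{y+r-1}\tr\big(\cL_y(\Gamma)(\psi_xX_x+\psi_{x+1}Y_x)\big).
\end{split}
\end{equation}

\medskip\noindent\textbf{Step 3.}
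The operator $\Phi_{y+r}\log\Gamma^y$ commutes with $\tau_yH$, $L_{i,y}$ and $L_{i,y}^*$, so it contributes zero. By Lemma~\ref{lem:diss}, the first term on the right of \eqref{eq:local} is therefore at most $\av{\Phi_{y+r}\Omega_y}$.

If $y\notin B_N$, then $\Phi_x=0$ and $\psi_x=c$ for $y\le x\le y+r$. The second term of \eqref{eq:local} then telescopes as well, and the same argument bounds it by $c\norm\Omega/N$. There are $O(\ell)$ such $y$, which accounts for the last term of \eqref{eq:evolution}.

\medskip\noindent\textbf{Step 4.}
Let $y\in B_N$ and $y\le x<y+r$. Let $(\psi,D)$ be either $(\psi_x,X_x-\widehat X_x)$ or $(\psi_{x+1},Y_x)$. These operators act on the sites $1,\dots,y+r$, and $\psi$ commutes with $D$ by \eqref{eq:commute}. We claim that
\begin{equation}\label{eq:onesided}
\tr\big(\cL_y(\Gamma)\psi D\big)\le C\delta_y .
\end{equation}

Write $\cL_y(\Gamma)=\sum_iL_{i,y}\Gamma L_{i,y}^*+V\Gamma+\Gamma V^*$, with $\norm V\le C$. By Cauchy--Schwarz and \eqref{eq:Dbounds}, the last two terms contribute at most $C\|D\sqrt\Gamma\|_2\le C\delta_y$.

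For a jump term, let $L=L_{i,y}$ and let $D_+$ be the positive part of $D$. Since $\psi$ commutes with $D$ and $0\le\psi\le2c$, we have $\psi D\le2cD_+$. By \eqref{eq:Dbounds}, $\norm{D_+}\le\log(\ell+2)$. The state $\gamma_m^{\otimes r}$ is a function of the charge in the window, so $L$ commutes with $\widehat\Gamma$. Hence $L\widehat\Gamma L^*\le\norm L^2\widehat\Gamma$, and
\begin{align*}
\tr(L\Gamma L^*D_+)&\le\tr(L\widehat\Gamma L^*D_+)+C\eps_y\log\ell\\
&\le C\tr(\widehat\Gamma D_+)+C\eps_y\log\ell\\
&\le C\av{D_+}+C\eps_y\log\ell\le C\delta_y .
\end{align*}
This proves \eqref{eq:onesided}.

\medskip\noindent\textbf{Step 5.}
It remains to evaluate $\tr(\cL_y(\Gamma)\psi_x\widehat X_x)$. Replacing $\Gamma^{y+r}$ by $\widehat\Gamma$ costs $O(\eps_y\log\ell)$. Since $\widehat\Gamma$ commutes with $\tau_yH$, $L_{i,y}$ and $L_{i,y}^*$,
\begin{equation}\label{eq:LGhat}
\cL_y(\widehat\Gamma)=\widehat\Gamma\,\Omega_y .
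\end{equation}
Inserting this and \eqref{eq:onesided} into \eqref{eq:local}, and summing over $y$, gives \eqref{eq:evolution}.
\end{proof}

\section{Cancellation Rule: Proof of Proposition \ref{prop:cancel}.}\label{sec:cancel}

The operator $\Omega$ is centered on every charge sector of its window. This removes all terms of \eqref{eq:evolution} except those that form the macroscopic entropy flux.

\begin{proof}
The claim about the marginal is immediate. The bounds \eqref{eq:support} follow from $0\le Q_y\le y$ and $0\le Q_N-Q_y\le N-y$. For the second, we use that the law of $Q_N/N$ is independent of time and concentrates at $\sh_0(1)$.

\medskip\noindent\textbf{Step 1.}
Put $M_r=\sum_{k=1}^rkn_k$. Each $L_i$ commutes with $\gamma_m^{\otimes r}f(Q_r)$, and $\Omega$ is a sum of commutators $[L_i,L_i^*]$. By cyclicity of the trace and the definition of $J$,
\begin{equation}\label{eq:cancel}
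\av{\Omega f(Q_r)}_m=0\quad\text{for every function }f,\qquad\av{\Omega M_r}_m=J(m).
\end{equation}
For an operator $A$ on the sites $1,\dots,r$ and any function $g$, the definition of $\widehat\Gamma$ gives
\begin{equation}\label{eq:replace}
\tr\big(\widehat\Gamma\,g(Q_y,\sm_y)\,\tau_yA\big)=\av{g(Q_y,\sm_y)\av A_{\sm_y}}.
\end{equation}
With $\Gamma$ in place of $\widehat\Gamma$, the same identity holds up to an error $\norm{g(Q_y,\sm_y)}\norm A\eps_y$.

In the rest of the proof, derivatives of $\varphi$ are evaluated at $(t,y/N,Q_y/N)$, and functions of the density are evaluated at $\sm_y$.

\medskip\noindent\textbf{Step 2.}
We prove \eqref{eq:A} and \eqref{eq:B}. The generator $\cL_y$ acts on $\Phi_x$ only if $x$ lies in its window, and it does not act on functions of $Q_y$. Taylor's formula in the height variable gives
\[
N\sum_x\tr\big(\cL_y(\Gamma)\Phi_x\big)=\tr\Big(\cL_y(\Gamma)\,\partial_z\varphi\;\tau_y\big((r+1)Q_r-M_r\big)\Big)+O(N^{-1}).
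\]
This is bounded for all $y$. For $y\in B_N$ it equals $-\av{J\partial_z\varphi}+O(\eps_y)$, by \eqref{eq:LGhat}, \eqref{eq:cancel} and \eqref{eq:replace}. Now integrate the time derivative of $N^{-1}\sum_x\av{\Phi_x}$ over $[0,T]$. Using \eqref{eq:deltasmall} and the initial profile, we obtain \eqref{eq:A}.

For a test function, $\sum_y(\Phi_{y+1}-\Phi_y)=0$, while
\[
N(\Phi_{y+1}-\Phi_y)=\partial_\xi\varphi+n_{y+1}\partial_z\varphi+O(N^{-1}).
\]
Taking expectations and using \eqref{eq:replace} gives \eqref{eq:B}.

\medskip\noindent\textbf{Step 3.}
Let $\varphi\ge0$ be a test function. We evaluate the three main sums in \eqref{eq:evolution}. In each of them, only sites in the bulk contribute.

For the first sum, apply \eqref{eq:Dbounds} with $x=y$, followed by \eqref{eq:Xhat} and \eqref{eq:replace}. This gives
\begin{equation}\label{eq:term1}
\av{(\partial_t\Phi_y)X_y+(\partial_t\Phi_{y+1})Y_y}=\av{\eta\,\partial_t\varphi}+O(\delta_y).
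\end{equation}

For the second sum, use $\Omega_y=\tau_{y+1}w-\tau_yw$ and sum by parts. Since $w$ does not act on site $r$, we have $\av{wn_r}_m=mW(m)$. Hence
\begin{equation}\label{eq:term2}
\begin{split}
\sum_y\av{\Phi_{y+r}\Omega_y}&=-\sum_y\av{(\Phi_{y+r}-\Phi_{y+r-1})\,\tau_yw}\\
&=-\frac1N\sum_{y\in B_N}\Big(\av{W\partial_\xi\varphi+\sm_yW\partial_z\varphi}+O(\delta_y)\Big).
\end{split}
\end{equation}

For the third sum, let $x=y+k-1$ with $1\le k\le r$. Taylor's formula gives
\[
\psi_x=c-(r+1-k)\,\partial_\xi\varphi-(n_{y+k}+\dots+n_{y+r})\,\partial_z\varphi+O(N^{-1}).
\]
Multiplying by \eqref{eq:Xhat} and summing over $k$, we find
\[
\sum_{x=y}^{y+r-1}\psi_x\widehat X_x=cF_0-F_1\,\partial_\xi\varphi-F_2\,\partial_z\varphi+O(N^{-1}\log\ell).
\]
With $Q=\tau_yQ_r$ and $M=\tau_yM_r$, the three operators are
\begin{align*}
F_0&=\lambda Q+r\log(1-\sm_y),\\
F_1&=\lambda\big((r+1)Q-M\big)+\tfrac12r(r+1)\log(1-\sm_y),\\
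F_2&=\tfrac12\lambda\,Q(Q+1)+M\log(1-\sm_y).
\end{align*}
In $F_2$ we used $\sum_{k\le k'}n_kn_{k'}=\frac12Q_r(Q_r+1)$. By \eqref{eq:cancel} and \eqref{eq:replace}, only the terms containing $M$ survive when paired with $\widehat\Gamma\Omega_y$. Therefore
\begin{equation}\label{eq:term3}
\tr\Big(\widehat\Gamma\,\Omega_y\sum_x\psi_x\widehat X_x\Big)=\av{\lambda J\,\partial_\xi\varphi-J\log(1-\sm_y)\,\partial_z\varphi}+O(\delta_y).
\end{equation}

\medskip\noindent\textbf{Step 4.}
Add \eqref{eq:term1}, \eqref{eq:term2} and \eqref{eq:term3}. The coefficient of $\partial_\xi\varphi$ is $\lambda J-W=q$. Since $\eta=m\lambda+\log(1-m)$, the coefficient of $\partial_z\varphi$ is
\[
-J\log(1-m)-mW=mq-\eta J .
\]
At $t=0$ and $t=T$ we have $\cS=(c/N)\tr\Gamma\log\Gamma=O(1)$. Integrating \eqref{eq:evolution} over $[0,T]$ and using \eqref{eq:deltasmall} proves \eqref{eq:C}.
\end{proof}

\section{Selection of the Entropy Solution: Proof of Proposition \ref{prop:selection}.}\label{sec:selection}

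We show that the top of the support of $\mu$ is a subsolution and that the bottom is a supersolution. The choice of test function follows \cite{DOW}, and the covariance inequality in Step 4 is of the type introduced by Tartar \cite{Tar}.

\begin{proof}
\noindent\textbf{Step 1.}
Let $\mathcal K$ be the support of the $(t,\xi,z)$-marginal of $\mu$. It is compact. It projects onto $[0,T]\times[0,1]$, because the $(t,\xi)$-marginal is Lebesgue measure. Define
\[
\sh^+(t,\xi)=\max\{z:(t,\xi,z)\in\mathcal K\},\qquad\sh^-(t,\xi)=\min\{z:(t,\xi,z)\in\mathcal K\}.
\]
Then $\sh^+$ is upper semicontinuous and $\sh^-$ is lower semicontinuous. By \eqref{eq:support}, both take the prescribed values at $\xi=0$ and $\xi=1$.

Identity \eqref{eq:A} contains no $\xi$-derivative. By mollification, it extends to
\[
\varphi=(T-t)\,g\big(\pm(z-\sh_0(\xi))-\bar Jt\big),\qquad g(s)=s_+^3,\qquad\bar J=\max_{[0,1]}|J|.
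\]
For this $\varphi$, the right side of \eqref{eq:A} vanishes and the integrand on the left is at most $-g$. Hence $|z-\sh_0(\xi)|\le\bar Jt$ on $\mathcal K$, and $\sh^\pm(0,\cdot)=\sh_0$.

\medskip\noindent\textbf{Step 2.}
Let $\zeta$ be smooth, and suppose that $\sh^--\zeta$ has a strict local minimum, equal to zero, at a point $p\in(0,T)\times(0,1)$. Choose a smooth cutoff $\chi\ge0$ that equals one near $p$ and is supported in a closed ball on which the minimum is strict. For $\alpha>0$, put
\[
\varphi=\chi(t,\xi)\,g_\alpha\big(z-\zeta(t,\xi)\big),\qquad g_\alpha(s)=(\alpha-s)_+^3 .
\]
By lower semicontinuity, the set of points of the ball where $\sh^--\zeta\le\alpha$ shrinks to $\{p\}$ as $\alpha\to0$. For small $\alpha$, the derivatives of $\chi$ therefore do not contribute on $\mathcal K$, and there
\[
(\partial_t,\partial_\xi,\partial_z)\varphi=\chi\,|g_\alpha'|\;(\partial_t\zeta,\ \partial_\xi\zeta,\ -1).
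\]
The measure $\chi|g_\alpha'|\mu$ is nonzero, since $(p,\zeta(p))\in\mathcal K$. Normalize it to a probability measure, and let $\pi$ be a limit point of its $m$-marginal as $\alpha\to0$. Write $\E$ and $\Cov$ for expectation and covariance under $\pi$. Then \eqref{eq:A} and \eqref{eq:B} give
\begin{equation}\label{eq:means}
\partial_t\zeta(p)=-\E J,\qquad\partial_\xi\zeta(p)=\E m=:\bar m .
\end{equation}
Inequality \eqref{eq:C} gives
\[
\E\big[\eta\,\partial_t\zeta(p)+q\,\partial_\xi\zeta(p)-mq+\eta J\big]\ge0 .
\]
In view of \eqref{eq:means}, this reads
\begin{equation}\label{eq:Tartar}
\Cov(m,q)-\Cov(\eta,J)\le0 .
\end{equation}

\medskip\noindent\textbf{Step 3.}
Suppose instead that $\sh^+-\zeta$ has a strict local maximum, equal to zero, at $p$. The same construction with $g_\alpha(s)=(\alpha+s)_+^3$ yields a probability measure satisfying \eqref{eq:means}. By Jensen's inequality,
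\[
\partial_t\zeta(p)+J(\partial_\xi\zeta(p))=J(\E m)-\E J\le0 .
\]
Hence $\sh^+$ is a viscosity subsolution.

\medskip\noindent\textbf{Step 4.}
We claim that the measure $\pi$ of Step 2 is a Dirac mass. Suppose that it is not. Then $0<\bar m<1$, and we may define
\[
\tilde\eta(m)=\int_{\bar m}^m\big(\eta'(s)-\eta'(\bar m)\big)\dd s,\qquad
\tilde q(m)=\int_{\bar m}^m\big(\eta'(s)-\eta'(\bar m)\big)J'(s)\dd s .
\]
The pair $(\tilde\eta,\tilde q)$ differs from $(\eta,q)$ by constants and a multiple of $(m,J)$. The left side of \eqref{eq:Tartar} is unchanged by this replacement, so it equals
\[
\E\big[(m-\bar m)\,\tilde q-(J-J(\bar m))\,\tilde\eta\big]+(\E\tilde\eta)\big(\E J-J(\bar m)\big).
\]
The expression in square brackets is
\[
\frac12\int_{\bar m}^m\int_{\bar m}^m\big(\eta'(s)-\eta'(s')\big)\big(J'(s)-J'(s')\big)\dd s\dd s',
\]
which is nonnegative because $\eta'$ and $J'$ are increasing. Both factors of the remaining product are strictly positive, because $\eta$ and $J$ are strictly convex and $\pi$ is not a Dirac mass. This contradicts \eqref{eq:Tartar}.

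Thus $\pi$ is a Dirac mass, and \eqref{eq:means} gives $\partial_t\zeta(p)+J(\partial_\xi\zeta(p))=0$. Hence $\sh^-$ is a viscosity supersolution.

\medskip\noindent\textbf{Step 5.}
By Step 1 and (P1), $\sh^+\le\sh^-$ on $[0,T)\times[0,1]$. The reverse inequality holds by definition. The common value $\sh$ is a continuous viscosity solution, and the part of $\mathcal K$ with $t<T$ is its graph.
\end{proof}

\section{Relative Entropy and Local Equilibrium: Proof of Theorem \ref{thm:entropy}.}\label{sec:entropy}

We first identify the entropy per site in time average. We then pass to a fixed time by using its almost monotone decay. The reductions of Section~\ref{sec:method} remain in force.

\begin{proof}
\noindent\textbf{Step 1.}
Fix $t>0$ and $T>t$, and let $\mu$ be a limit point of $\mu_N$. We know that $z=\sh$ holds $\mu$-almost everywhere. Take $\varphi=zf$ in \eqref{eq:A} and \eqref{eq:B}, with $f\in C_c^\infty((0,T)\times(0,1))$. This shows that, conditionally on time and position, $m$ has mean $u$ and $J(m)$ has mean $-\partial_t\sh$. By (P2), $-\partial_t\sh=J(u)$ almost everywhere. Strict convexity of $J$ forces $m=u$, $\mu$-almost everywhere.

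\medskip\noindent\textbf{Step 2.}
Put $s_N(t')=N^{-1}\tr\Gamma_{t'}\log\Gamma_{t'}=N^{-1}\sum_x\av{X_x+Y_x}$. By \eqref{eq:XYbounds}, the sites outside the bulk contribute $O(\ell/N)$. By \eqref{eq:Dbounds} and \eqref{eq:replace}, each $y\in B_N$ satisfies
\[
\av{X_y+Y_y}=\av{\eta(\sm_y)}+O(\delta_y).
\]
Step 1 and \eqref{eq:deltasmall} therefore give, for $0<\alpha<t$,
\[
\lim_{N\to\infty}\int_{t-\alpha}^ts_N(t')\dd t'=\int_{t-\alpha}^t\int_0^1\eta(u(t',\xi))\dd\xi\dd t' .
\]
By \eqref{eq:global}, $s_N(t)\le s_N(t')+2\alpha\norm w$ for all $t'\in[t-\alpha,t]$. Average over $t'$, let $N\to\infty$, and then let $\alpha\to0$. Since $u\in C([0,\infty);L^1(0,1))$, we obtain
\begin{equation}\label{eq:sN}
\limsup_{N\to\infty}s_N(t)\le\int_0^1\eta(u(t,\xi))\dd\xi .
\end{equation}

\medskip\noindent\textbf{Step 3.}
Write $u=u(t,\cdot)$ and $u^\kappa=\kappa+(1-2\kappa)u$. By Theorem~\ref{thm:main}, $\av{n_{\lceil N\xi\rceil}}$ converges to $u$ weakly-$*$ in $L^\infty$. The cell averages of $u^\kappa$ converge almost everywhere and stay in $[\kappa,1-\kappa]$. Hence
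\[
\frac1N\tr\Gamma_t\log\gamma_t^{N,\kappa}\longrightarrow\int_0^1\big(u\log u^\kappa+(1-u)\log(1-u^\kappa)\big)\dd\xi .
\]
Together with \eqref{eq:sN}, this gives
\[
\limsup_{N\to\infty}\frac1NS\big(\Gamma_t,\gamma_t^{N,\kappa}\big)\le\int_0^1\Big(u\log\frac u{u^\kappa}+(1-u)\log\frac{1-u}{1-u^\kappa}\Big)\dd\xi .
\]
The theorem follows, since $u^\kappa\ge(1-2\kappa)u$ and $1-u^\kappa\ge(1-2\kappa)(1-u)$.
\end{proof}

\section{The Infinite Chain: Proof of Theorem \ref{thm:line}.}\label{sec:line}

Both the microscopic and the macroscopic dynamics propagate at finite speed, so the infinite chain can be replaced by a finite one.

\begin{proof}
We use the Lieb--Robinson estimate of \cite{NVZ} in the following form. There are constants $C,b,v_0>0$ with this property. Let $A$ be supported on at most two sites of an interval $I$, at distance at least $d$ from its complement. Then the Heisenberg evolutions of $A$ for time $s$ in the infinite chain and in the chain $I$ differ in norm by at most
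\[
C(1+s)\norm A\,e^{-b(d-v_0s)} .
\]

Fix $t$, and let $f\in C_c(\R)$ be supported in $[-a,a]$. Choose an integer $\Lambda>a+1+t\max(v_0,\max|J'|)$, and let $I=\{-\Lambda N+1,\dots,\Lambda N\}$. The squared observable in \eqref{eq:profile} is a combination of the operators $\one$, $n_x$ and $n_xn_{x'}$, with $|x|,|x'|\le aN$ and with bounded total weight. Up to an exponentially small error, its expectation at time $Nt$ can therefore be computed in the chain $I$, started from the restriction of $\omega^N$.

Theorem~\ref{thm:main} applies to this chain, after rescaling space and time by $2\Lambda$. The limiting profile is the derivative of the solution of \eqref{eq:HJ} on $[-\Lambda,\Lambda]$. By (P2) and (P3), it agrees at time $t$ with the Kruzhkov solution on $[-a,a]$. This proves the theorem.
\end{proof}

\end{document}
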